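\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathscr{C}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\supp}{supp}

\title{Random quantum circuits with general gates: The~butterfly~cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spreading of a local operator under a brickwork random quantum circuit on $\Z$, $d\geq2$. The law of the gates is subject to an irreducibility condition only. It may be supported on a finite universal set, or on an arbitrarily small neighborhood of a fixed gate. We prove that there is a deterministic convex body $\Upsilon$ such that the averaged squared commutator of two traceless local operators is exponentially small outside $t\Upsilon$, and converges at a polynomial rate to its fully scrambled value inside $t\Upsilon$. In particular, the butterfly velocity exists in every direction, and the size of the operator obeys a law of large numbers at the scale $t^d$.

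\textbf{Keywords:} random quantum circuit, butterfly velocity, out-of-time-order correlator, operator spreading, shape theorem, front propagation

\textbf{2020 Mathematics Subject Classification:} 82C10, 60K35, 81P45
\end{abstract}

\section{Introduction}

We are concerned with the behavior, for large $t$ and $x$, of the quantity
\begin{equation}\label{eq:basic}
 \mathcal{C}_t(x):=\E\,\bigl\|[\alpha_t(A),B_x]\bigr\|_2^2,\qquad x\in\Z,\ t\in\mathbb{N}.
\end{equation}
Here $d\geq2$, and each site carries a copy of $\mathbb{C}^q$, $q\geq2$. The operators $A,B$ belong to the union $\A$ of the matrix algebras $\A_X$ of finite sets $X\subset\Z$, and $B_x$ is the translate of $B$ by $x$. We write $\tau$ for the normalized trace, $\|A\|$ for the operator norm, and $\|A\|_2^2:=\tau(A^*A)$.

The random automorphism $\alpha_t$ consists of $t$ steps of a brickwork circuit. A step has $2d$ layers: for $i=1,\dots,d$ in turn, one acts on all edges $\{x,x+e_i\}$ with $x_i$ even, and then on all such edges with $x_i$ odd. To act on an edge means to conjugate by a unitary gate on its two sites. The gates are independent and have a common law $\nu$ on $\mathrm{U}(q^2)$.

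The function \eqref{eq:basic} is the standard measure of quantum scrambling, and the speed of its front is called the butterfly velocity, see e.g.\ \cite{SS,KHN}. For the Haar measure $\nu$, it was studied in \cite{NVH,KRPS}; for some other invariant ensembles on the line, see \cite{HJ,TB1,TB2}. We compare our results with these works after the statements.

Our only assumption is that
\begin{equation}\label{as}\tag{A}
 \begin{gathered}
 \text{the group generated by $\{U^{-1}V\mid U,V\in\supp\nu\}$ acts irreducibly,}\\
 \text{by conjugation, on the traceless complex $q^2\times q^2$ matrices.}
 \end{gathered}
\end{equation}
It holds if $\supp\nu$ contains the identity together with a universal set of gates, or together with generators of the two-qubit Clifford group. It also holds whenever $\supp\nu$ has an interior point. Thus any fixed gate with an arbitrarily small random error of this kind is allowed.

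Let $|\cdot|$ be the maximum norm on $\R$. We set $\La_r(w):=\{x\in\Z\mid |x-w|\leq r\}$ and $\La_r:=\La_r(0)$. For finite $X,Y\subset\Z$, let
\begin{equation}\label{eq:G}
 G_t(X,Y):=\frac12\,\E\iint\bigl\|[\alpha_t(U),V]\bigr\|_2^2\,dU\,dV,
\end{equation}
with the Haar measures on the unitary groups of $\A_X$ and $\A_Y$. This number lies in $[0,1]$ and increases with $X$ and $Y$, see \eqref{eq:dual}; for an infinite $Y$ we take the supremum over its finite subsets. We write $x$ in place of $\{x\}$. For a direction $\xi\in S^{d-1}$, define
\begin{equation}\label{eq:speed}
 c_*(\xi):=\inf\Bigl\{a\in\mathbb{R}\Bigm| \sum_{x\cdot\xi\geq at}G_t(\La_1,x)\ \text{decays exponentially in } t\Bigr\}.
\end{equation}
This speed describes the far tail of the front. Our first result says that, below it, the signal from a macroscopic box is already of order one.

\begin{theorem}\label{thm:dir}
Let \eqref{as} hold, and let $\xi\in S^{d-1}$, $a<c_*(\xi)$, $\eta>0$. Then
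\begin{equation}\label{eq:dir}
 \liminf_{t\to\infty}G_t\bigl(\La_{\eta t},\{x\mid x\cdot\xi\geq at\}\bigr)>0.
\end{equation}
\end{theorem}

To treat all directions at once, consider the set
\begin{equation}\label{eq:Ups}
 \Upsilon:=\bigl\{v\in\R\mid v\cdot\xi\leq c_*(\xi)\ \text{for all } \xi\in S^{d-1}\bigr\}.
\end{equation}
The main result is that, at the scale $t$, the boundary of $\Upsilon$ separates complete scrambling from its complete absence.

\begin{theorem}\label{thm:main}
Let \eqref{as} hold. Then $\Upsilon$ is a compact convex set with non-empty interior, and $c_*$ is its support function. Let $A,B\in\A$ be traceless.
\begin{enumerate}
\item For any closed set $\K\subset\R\setminus\Upsilon$, there exist $C,\gamma>0$ such that
\begin{equation}\label{eq:out}
 \mathcal{C}_t(x)\leq Ce^{-\gamma t},\qquad x\in t\K,\ t\geq1.
\end{equation}
\item For any compact set $\K\subset\inter\Upsilon$, there exist $C,\gamma>0$ such that, for $x\in t\K$ and $t\geq1$,
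\begin{gather}
 \bigl|\E\,\tau\bigl(\alpha_t(A)^*B_x^*\,\alpha_t(A)B_x\bigr)\bigr|\leq Ct^{-\gamma},\label{eq:otoc}\\
 \bigl|\mathcal{C}_t(x)-2\|A\|_2^2\|B\|_2^2\bigr|\leq Ct^{-\gamma}.\label{eq:in}
\end{gather}
\end{enumerate}
\end{theorem}

By the Borel--Cantelli lemma, exponential decay as in \eqref{eq:out} holds also for almost every circuit. In \eqref{eq:otoc} the expectation cannot be dropped in general, since for Clifford gates and Pauli operators the trace equals $\pm1$.

Nahum, Vijay and Haah \cite{NVH} showed that, for Haar gates, \eqref{eq:basic} is given by a classical growth process. They used it to describe the asymptotic shape for $d\geq2$, and conjectured that their picture holds for generic dynamics. Theorem~\ref{thm:main} proves the part of this picture that concerns the shape, for all gate laws satisfying \eqref{as}. We do not address the width of the front, or circuits without any randomness.

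The works \cite{HJ,TB1,TB2} deal with $d=1$, and use the symmetry of $\nu$ to obtain a classical model. For general gates, the Lieb--Robinson bound \cite{LR} confines the front from outside only. Results on scrambling and unitary designs give bounds, up to constant or larger factors, on the depth that randomizes a finite system; see \cite{BF,BHH,HM} and, for non-Haar gates, \cite{YSMY}. To our knowledge, the existence of a butterfly velocity for general gates in dimension $d\geq2$ was open.

There are two obstacles. First, for a general $\nu$ the averaged dynamics is not a classical Markov chain, because different Pauli strings interfere. Second, even when it is classical, it need not be monotone. Monotonicity underlies the shape theorems for contact processes \cite{DG} and for deterministic recursions \cite{Wei}, where sets of the form \eqref{eq:Ups} appear. The recent shape theorem \cite{BCC} for non-monotone particle systems is one-dimensional. We use instead the duality between the circuit and its time reversal, together with the growth of entropy.

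We state one consequence of Theorem~\ref{thm:main}. By a \emph{string} we mean a tensor product of generalized Pauli (Weyl) matrices, finitely many of which differ from $1$. The strings form an orthonormal basis of $\A$.

\begin{proposition}\label{prop:size}
Let \eqref{as} hold, and let $A\in\A$ be traceless with $\|A\|_2=1$. Choose a string $P$ with probability $\E|\tau(P^*\alpha_t(A))|^2$, and let $N_t$ be the size of its support. Then $t^{-d}N_t\to(1-q^{-2})\operatorname{vol}(\Upsilon)$ in probability.
\end{proposition}

Section~\ref{sec:tools} shows that an evolving operator fills a volume of order $t^d$, is locally in equilibrium, and can be restarted from any site that it occupies. Section~\ref{sec:dir} contains the proof of Theorem~\ref{thm:dir}. In Subsection~\ref{sub:out} we prove the first item of Theorem~\ref{thm:main}. In Subsection~\ref{sub:in} we show that each velocity in $\inter\Upsilon$ is attained with positive probability, raise this probability to $1$, and deduce the second item and Proposition~\ref{prop:size}.

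\section{Technical tools}\label{sec:tools}

From now on \eqref{as} is assumed. Positive constants $c,C$ do not depend on time and may change from line to line. Sites of $2\Z$ are called \emph{even}, and $X^r$ is the $r$-neighborhood of $X$.

\subsection{Properties of the averaged evolution}

We regard $\A_X$, with the norm $\|\cdot\|_2$, as a Hilbert space $\Hs_X=\bigotimes_{x\in X}\Hs_x$. Then automorphisms act as unitary operators. Let $E_X$ be the normalized partial trace over $X$, and $\Pi_X:=1-E_X$. Thus $\Pi_X$ projects onto the strings whose support meets $X$, and $\Pi_X\leq\Pi_{X\cup Y}\leq\Pi_X+\Pi_Y$.

An \emph{ensemble} is a density matrix $\rho=\E\kb{A}{A}$ on some $\Hs_X$; here $A$ is a random element of $\A_X$. We set $\rho[Y]:=\tr(\rho\Pi_Y)$, and say that $\rho$ \emph{occupies} $Y$ if $\rho[Y]=1$. Ensembles, and other operators $\sigma$ on which the channels below act, are extended to further sites by the factor $\kb11$. Their trace and Hilbert--Schmidt norms are denoted by $|\sigma|_1$ and $|\sigma|_2$.

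Let $\Phi\sigma:=\E\,\alpha_1\sigma\alpha_1^{-1}$ be the channel of one step. Its adjoint $\hat\Phi$ is the channel of the \emph{reversed} circuit, which has inverse gates and the opposite order of layers. Both commute with even translations. Since $\int\|[A,V]\|_2^2\,dV=2\|\Pi_YA\|_2^2$ for the Haar measure of $\A_Y$, we have
\begin{equation}\label{eq:dual}
 G_t(X,Y)=(\Phi^t\omega_X)[Y]=(\hat\Phi^t\omega_Y)[X],
\end{equation}
where $\omega_X:=\int\kb UU\,dU$ is the normalized identity of $\Hs_X$. In particular, $G_t$ is monotone and subadditive in each argument. For $A\in\A_X$ and $B\in\A_Y$,
\begin{equation}\label{eq:CG}
 \E\|[\alpha_t(A),B]\|_2^2\leq4\|B\|^2\,\E\|\Pi_Y\alpha_t(A)\|_2^2\leq4q^{2|X|}\|B\|^2\|A\|_2^2\,G_t(X,Y).
\end{equation}

The automorphisms $\alpha_t^{\pm1}$ map $\A_X$ into $\A_{X^{2t}}$, and $E_X$ projects onto the commutant of $\A_X$. Hence $\alpha_t^{\pm1}\Pi_X\alpha_t^{\mp1}\leq\Pi_{X^{2t}}$, and
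\begin{equation}\label{eq:loc}
 (\Phi^t\rho)[X^{2t}]\geq\rho[X],\qquad (\Phi^t\rho)[X]\leq\rho[X^{2t}].
\end{equation}
A part of a step obeys the same bounds as a whole step.

Let $M_e$ be the channel of one gate on an edge $e$, and let $T_Y$ be the channel of a Haar unitary on a finite set $Y$. By Schur's lemma, $T_Y$ is the $|\cdot|_2$-orthogonal projection onto the operators of the form $E_Y\otimes\sigma+\Pi_Y\otimes\sigma'$. More explicitly, let $P_0=1,P_1,\dots,P_N$ be the strings on $Y$, so that $N=q^{2|Y|}-1$. Then
\begin{equation}\label{eq:twirl}
 T_Y\kb AA=\frac1N\sum_{i,k\geq1}\kb{P_k\otimes A_i}{P_k\otimes A_i}\qquad\text{for } A=\sum_{i\geq1}P_i\otimes A_i.
\end{equation}
Clearly, $M_eT_e=T_eM_e=T_e$. If $|M_e\sigma|_2=|\sigma|_2$, then, by strict convexity, all gates from $\supp\nu$ give the same image of $\sigma$. By \eqref{as} and Schur's lemma, this forces $\sigma=T_e\sigma$. Therefore, in the operator norm induced by $|\cdot|_2$,
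\begin{equation}\label{eq:gap}
 \lambda:=\|M_e-T_e\|<1.
\end{equation}
We use \eqref{as} only through \eqref{eq:gap}, which passes to adjoints. Consequently, \emph{all statements below hold for the reversed circuit as well}.

We will need to observe the operator without changing its averaged evolution. Let $W$ be the unitary on $\Hs_e$ given by conjugation with a random gate, and let $\bar W:=\E W$. Applying \eqref{eq:gap} to $\kb A1$ with a traceless $A$, we get $\|\bar W\Pi_e\|\leq\lambda$. The decomposition
\[
 M_e\sigma=\bar W\sigma\bar W^*+\E\,(W-\bar W)\sigma(W-\bar W)^*
\]
into completely positive maps defines a measurement with two outcomes. We say that the edge is \emph{silent} in the first case and \emph{clicks} in the second. All Kraus operators here commute with $\Pi_e$, and those of a click vanish on the range of $E_e$. Thus, after a click, the ensemble occupies $e$. With $p:=1-\lambda^2$, we have $\bar W^*\bar W\leq1-p\Pi_e$. Hence, if some edges of one layer cover $X$, and the incoming ensemble is $\rho$, then
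\begin{equation}\label{eq:click}
 \mathbb{P}(\text{one of these edges clicks})\geq p\,\rho[X].
\end{equation}

\subsection{Around the spectral gap}

The next lemma collects one-dimensional estimates of a known type, cf.\ \cite{Zn,BHH,YSMY}.

\begin{lemma}\label{lem:gap}
\begin{enumerate}
\item If $Y$ is the vertex set of a self-avoiding path with edges $f_1,\dots,f_k$, then $|\sigma-T_Y\sigma|_2^2\leq5\sum_i|\sigma-T_{f_i}\sigma|_2^2$.
\item There exists $\kappa<1$ such that the channel $\Psi$ of the two layers on a single infinite line satisfies $|\Psi\sigma|_2\leq\kappa|\sigma|_2$ for all $\sigma$ orthogonal to $\Omega:=\kb11$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. On one site, let $\mathsf o:=\kb11$ and $\mathsf s:=q^{-1}\mathrm{id}$. These unit vectors have scalar product $1/q$. On its own two sites, $T_e$ projects onto the span of $\mathsf{oo},\mathsf{ss}$, and
\[
 T_e(\mathsf{os})=T_e(\mathsf{so})=\mu(\mathsf{oo}+\mathsf{ss}),\qquad \mu:=\frac{q}{q^2+1}\leq\frac25.
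\]
So a vector fixed by $T_e$ for all edges of a connected graph is fixed by $T_V$, where $V$ is the vertex set. For adjacent edges $e,f$, the range of $T_eT_fT_e$ lies in the span of $\mathsf{ooo},\mathsf{sss},\mathsf{oos},\mathsf{sso}$. Modulo the first two vectors, $T_eT_fT_e$ acts there as $\mu^2$. Hence $\|T_eT_f-T_{e\cup f}\|=\mu$.

As in \cite[Lemma 6.3]{FNW}, the projections $Q_i:=1-T_{f_i}$ then satisfy $Q_iQ_{i+1}+Q_{i+1}Q_i\geq-\mu(Q_i+Q_{i+1})$, and the other pairs commute. Thus $Q:=\sum_iQ_i$ satisfies $Q^2\geq(1-2\mu)Q\geq Q/5$, which is the claim.

2. Let $J$ be a long segment containing the support of $\sigma$ and its $2$-neighborhood. Let $T^0,T^1$ and $M^0,M^1$ be the products of $T_e$ and of $M_e$ over the edges of the two layers in $J$. The detectability lemma \cite{AAV} states the following. If a sum of projections $Q_i$ has a gap $g$ above its kernel, and each $Q_i$ fails to commute with at most two others, then $\prod_i(1-Q_i)$ has squared norm at most $(1+g/4)^{-1}$ on the orthogonal complement of the kernel. Hence $\|T^1T^0-T_J\|^2\leq20/21$.

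Also, $\|M^j-T^j\|\leq\lambda$. So, if $|\psi|_2=1$ and $|M^1M^0\psi|_2^2\geq1-\eps$, then $(1-T^0)\psi$ and $(1-T^1)M^0\psi$ are $O(\sqrt\eps)$, and therefore so is $M^1M^0\psi-T^1T^0\psi$. It follows that $\|M^1M^0-T_J\|\leq\kappa<1$ uniformly in $J$. Finally, for $\sigma\perp\Omega$, we have $|T_J\sigma|_2=|\tr\sigma|\,(q^{2|J|}-1)^{-1/2}\to0$ as $J$ grows.
\end{proof}

We now combine the gap with an isoperimetric inequality, in the manner of Nash \cite{Nash}.

\begin{proposition}\label{prop:vol}
If an ensemble $\rho$ occupies $\Z$, then $\sum_x(\Phi^t\rho)[x]\geq ct^d$ for all large $t$.
\end{proposition}

\begin{proof}
For large $t$, all operators below are supported in $\La_{3t}$. For a string $P$, let $L_i(P)$ be the number of lines parallel to $e_i$ that meet its support. The two layers of direction $i$ act as a tensor product over these lines, and each factor preserves $\mathbb{C}\Omega$ and $\Omega^\perp$. By Lemma~\ref{lem:gap}, they contract by $\kappa^L$ on the span of those $\kb P{P'}$ with $L_i(P)\geq L$. In particular, $|\Phi^n\rho|_2\leq\kappa^n$.

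Let $R_L$ project onto the strings in $\La_{3t}$ with $L_i\leq L$ for all $i$. By \eqref{eq:loc}, the layers that precede direction $i$ map a string $P$ to a combination of strings with $L_i\geq5^{-d}L_i(P)$. Splitting $1-R_L$ according to the first $i$ with $L_i>L$, we obtain
\begin{equation}\label{eq:nash}
 |\Phi((1-R_L)\sigma)|_2\leq d\,\kappa^{5^{-d}L}|\sigma|_2.
\end{equation}
There are at most $e^{CL\log t}$ ways to choose up to $L$ lines in each direction. By the Loomis--Whitney inequality, at most $L^{d/(d-1)}$ sites lie on a chosen line of every direction. Hence
\[
 \log\operatorname{rank}R_L\leq CL\log t+CL^{d/(d-1)}.
\]

Start from $n=\lfloor t/2\rfloor$, $\sigma_n:=\Phi^n\rho$ and $k_n:=n\log(1/\kappa)$. Suppose that $|\sigma_n|_2\leq e^{-k_n}$ with $k_n\geq ct$. Take $L=c_0k_n^{1-1/d}$ with a small constant $c_0$. Then $\operatorname{rank}R_L\leq e^{k_n}$, and so $|R_L\sigma_n|_1\leq e^{-k_n/2}$. Put $\sigma_{n+1}:=\Phi((1-R_L)\sigma_n)$. By \eqref{eq:nash}, we may take $k_{n+1}=k_n+ck_n^{1-1/d}$. Since $\Phi$ contracts the trace norm, we arrive at
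\[
 |\Phi^t\rho-\sigma_t|_1\leq te^{-ct},\qquad |\sigma_t|_2\leq e^{-k_t},\qquad k_t\geq ct^d.
\]
For a small $\delta>0$, the projection $R$ onto the strings in $\La_{3t}$ with support of size at most $\delta t^d$ has rank at most $e^{k_t}$. Therefore $\tr(R\,\Phi^t\rho)\to0$. The sum in the statement is the mean size of the support, and the proof is complete.
\end{proof}

\subsection{Around entropy}

For $\rho_n:=\Phi^n\rho$, an edge $f$ and a set $Y$, define
\[
 h_n(f):=|\sqrt{\rho_n}-T_f\sqrt{\rho_n}|_2^2,\qquad h_n(Y):=\sum_{f\subset Y}h_n(f),\qquad H_n:=h_n(\Z).
\]
As in the entropy method for hydrodynamic limits \cite{GPV}, a bound on the total entropy gives local equilibrium at most places and times.

\begin{lemma}\label{lem:ent}
For every ensemble $\rho$, there exists $C$ such that $\sum_{n=1}^tH_n\leq Ct^d$ for all $t$.
\end{lemma}

\begin{proof}
Let $S$ be the von Neumann entropy and $D$ the relative entropy. Since $S(\rho_t)\leq Ct^d$, it suffices to prove that $H_n\leq C(S(\rho_n)-S(\rho_{n-1}))$. By Carath\'eodory's theorem, we may replace $\nu$ by a finitely supported law with the same $M_e$.

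For a set $\mathcal K$ of gates of the $n$-th step, let $I(\mathcal K)$ be the mutual information between these gates and the output. For all the gates together, it equals $S(\rho_n)-S(\rho_{n-1})$. As the gates are independent, the chain rule shows that $I$ is superadditive on disjoint sets.

Let $\mathcal K_f$ consist of the gate on $f$ and all gates of the step that can be reached from it by a time-ordered chain of overlapping gates. These sets have bounded diameter, so they split into boundedly many disjoint families. It remains to show that $h_n(f)\leq CI(\mathcal K_f)$.

The gates of $\mathcal K_f$ can be applied last. Let $W$ be their joint action, $\Psi$ their channel, $V$ the set of their sites, and $\sigma$ the square root of the ensemble after all the other gates. Since $D(\rho\|\rho')\geq|\sqrt\rho-\sqrt{\rho'}|_2^2$,
\begin{align*}
 I(\mathcal K_f)=\E D(W\sigma^2W^*\|\rho_n)&\geq\E|W\sigma W^*-\sqrt{\rho_n}|_2^2\\
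 &=|\sigma|_2^2-|\Psi\sigma|_2^2+|\Psi\sigma-\sqrt{\rho_n}|_2^2.
\end{align*}
By \eqref{eq:gap}, a vector whose norm is preserved by $\Psi$ is fixed by $T_e$ for every gate in $\mathcal K_f$, hence by $T_V$. There are finitely many shapes of $\mathcal K_f$, so $\|\Psi-T_V\|\leq1-c$. Thus both $|(1-T_V)\sigma|_2^2$ and $|\Psi\sigma-\sqrt{\rho_n}|_2^2$ are at most $CI(\mathcal K_f)$. As $\Psi$ commutes with $T_V$, the same is true for $|(1-T_V)\sqrt{\rho_n}|_2^2\geq h_n(f)$.
\end{proof}

We record three consequences of Lemma~\ref{lem:gap}. Let $Y$ be the vertex set of a self-avoiding path; any box is such a set. Then $|\sqrt{\rho_n}-T_Y\sqrt{\rho_n}|_2^2\leq5h_n(Y)$. The operator $(T_Y\sqrt{\rho_n})^2$ is positive, $T_Y$-invariant, and has trace at most $1$. Therefore,
\begin{equation}\label{eq:inv}
 |\rho_n-T_Y\rho_n|_1\leq9h_n(Y)^{1/2}.
\end{equation}
Next, let $0\leq R\leq1$ act on the factor $\Hs_Y$, and let $\langle1,R1\rangle=0$. From $\tr(R\rho_n)=|R^{1/2}\sqrt{\rho_n}|_2^2$ we get
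\begin{equation}\label{eq:effect}
 \tr(R\rho_n)\leq10h_n(Y)+4q^{-2|Y|}\tr R.
\end{equation}
Finally, $(T_Y\rho_n)[x]$ does not depend on $x\in Y$. Applying \eqref{eq:inv} to all translates of a shortest path from $0$ to $w$, we obtain
\begin{equation}\label{eq:shift}
 \sum_x\bigl(\rho_n[x+w]-\rho_n[x]\bigr)^2\leq C|w|H_n.
\end{equation}

The second entropy estimate concerns first moments. It extends the argument of \cite{ABIN} for depolarizing noise.

\begin{lemma}\label{lem:mix}
Let $0\leq\varphi\in\A$ with $\tau(\varphi)=1$, and let $O\in\A_X$. Then
\[
 |\E\,\tau(\alpha_n(\varphi)O)-\tau(O)|\leq C|X^{2n}|^{1/2}e^{-cn}\|O\|,
\]
where $c,C$ depend on $\nu$ and $q$ only.
\end{lemma}

\begin{proof}
For a state on an edge $e$ and an auxiliary system $Z$, write $D(e|Z)$ for its relative entropy with respect to the product of $\tau$ on $e$ and its marginal on $Z$. Let $\mathcal N$ be a unital channel on $e$ that strictly contracts $\|\cdot\|_2$ on traceless matrices. Then there is $\theta<1$, independent of $Z$ and of the state, such that $\mathcal N\otimes\mathrm{id}$ multiplies $D(e|Z)$ by at most $\theta$. This is \cite[Theorem 1.2]{GJLL}, applied to the symmetric map $(a,b)\mapsto(\mathcal N^*b,\mathcal Na)$. We use it for $\mathcal N=\bar W$.

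Let $f_1,\dots,f_k$ be the edges of a layer that meet $X$. The relative entropy with respect to $\tau$ on their union is $\sum_iD(f_i|f_1\dots f_{i-1})$. The gates on $f_1,\dots,f_{i-1}$ do not increase the $i$-th term, and the gate on $f_i$ contracts it by $\theta$. Iterating, we find that the relative entropy of $\E\alpha_n(\varphi)$ on $X$ is at most $\theta^n|X^{2n}|\log q$. Pinsker's inequality finishes the proof.
\end{proof}

Given a large time scale $t$, we always set
\[
 m:=\lceil\log^2t\rceil.
\]
For $n\in\{m-1,m\}$ and $|X|=O(t^d)$, the error in Lemma~\ref{lem:mix} is then at most $t^{-2}\|O\|$.

\subsection{Restarting from an occupied site}

The next lemma plays the role of a comparison principle. It says that an arbitrary ensemble spreads at least as well as a local one, up to a constant factor.

Let $\hat h_s^z$ be the function $h_s$ of the ensembles $\hat\Phi^s\omega_z$, and $\hat H_s:=\sum_{z\in\{0,1\}^d}\hat h^z_s(\Z)$. For $1\leq s\leq t$ and a suitable constant $C_0$, put
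\[
 g_s(y,z):=G_s(\La_2(y),z)-r_s(y,z),\qquad r_s(y,z):=C_0\bigl(\hat h^z_s(\La_{3m}(y))^{1/2}+t^{-1}\bigr).
\]

\begin{lemma}\label{lem:glue}
Let $t$ be large and $1\leq s\leq t$. For every ensemble $\rho$ and finite set $X$, there exist $\pi_y\geq0$, $y\in X$, such that $\sum_y\pi_y\geq p\,\rho[X]$ and
\[
 (\Phi^{m+s}\rho)[z]\geq\frac14\sum_{y\in X}\pi_y\max\{g_s(y,z),0\},\qquad z\in\Z.
\]
In particular, $(\Phi^{m+s}\rho)[z]\geq\frac p4\,\rho[y]\,g_s(y,z)$ for all $y,z$.
\end{lemma}

\begin{proof}
Order the edges of the first layer that meet $X$, and choose a site $y\in X$ in each. Let $\pi_y$ be the probability that this edge is the first to click, and let $\pi_y=0$ for the other sites. By \eqref{eq:click}, $\sum_y\pi_y\geq p\rho[X]$.

Condition on such an event. After the first step the ensemble is a mixture of unit vectors in the range of $\Pi_{\La_3(y)}$. Fix one of them, and let $A$ be its image under the next $m-1$ steps. Then $E_YA=0$ for $Y:=\La_{3m}(y)$. Let $B$ be a Haar unitary at $z$, evolved backwards through the last $s$ steps. It is unitary, independent of $A$, and has the ensemble $\hat\rho:=\hat\Phi^s\omega_z$. We have to show that
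\begin{equation}\label{eq:need}
 \E\|[A,B]\|_2^2\geq\tfrac12\,g_s(y,z).
\end{equation}
Put $Z:=Y\cup\La_{2s}(z)$, so that $B\in\A_Z$. Let $U$ be an independent Haar unitary on $Y$.

We first estimate the commutator with $UBU^*$ in place of $B$. In the notation of \eqref{eq:twirl}, write $B=\sum_{j\geq0}P_j\otimes B_j$ and $P_jP_k=\chi_{kj}P_kP_j$. Then
\[
 \int\|[A,UBU^*]\|_2^2\,dU=\frac1N\sum_{i,k\geq1}\sum_{j\geq0}\|A_iB_j-\chi_{kj}B_jA_i\|_2^2.
\]
For $j\geq1$ we have $\sum_{k\geq1}\chi_{kj}=-1$. Hence the right hand side is at least
\[
 \frac12\sum_{i,j\geq1}\|A_iB_j\|_2^2=\frac12\,\tau(A^*A\,\Gamma),\qquad\Gamma:=\sum_{j\geq1}B_jB_j^*.
\]
Here $\Gamma\in\A_Z$, $0\leq\Gamma\leq E_Y(BB^*)=1$ and $\tau(\Gamma)=\|\Pi_YB\|_2^2$. By Lemma~\ref{lem:mix} and \eqref{eq:dual},
\begin{equation}\label{eq:tw}
 \E\|[A,UBU^*]\|_2^2\geq\tfrac12\bigl(G_s(Y,z)-t^{-2}\bigr).
\end{equation}

To remove $U$, we truncate $A$, whose operator norm may be large. Let $\varphi,\varphi'\in\A_Z$ be the normalized partial traces of $\E A^*A$ and $\E AA^*$ over the complement of $Z$. By Lemma~\ref{lem:mix}, $\tau|\varphi-1|\leq t^{-2}$ and $\tau|\varphi'-1|\leq t^{-2}$. Let $R,R'$ be their spectral projections for $[0,2]$, and $A':=R'AR$. Then $\E\|A-A'\|_2^2\leq4t^{-2}$. Since $B$ and $UBU^*$ are unitary, replacing $A$ by $A'$ changes the left hand sides of \eqref{eq:need} and \eqref{eq:tw} by $O(t^{-1})$.

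For a deterministic $O\in\A_Z$,
\[
 \E\|[A',O]\|_2^2\leq2\tau(R\varphi R\,OO^*)+2\tau(R'\varphi'R'\,O^*O)\leq8\|O\|_2^2.
\]
So the averages of this quadratic form over $\hat\rho$ and over $T_Y\hat\rho$ differ by at most $8|\hat\rho-T_Y\hat\rho|_1$. Now \eqref{eq:need} follows from \eqref{eq:inv} and \eqref{eq:tw}.
\end{proof}

We call a time $s\leq t$ \emph{regular} if $\hat H_s=O(t^{d-1})$. By Lemma~\ref{lem:ent}, for a fixed $\eps>0$, each subinterval of $[1,t]$ of length $\eps t$ contains a regular time, with a constant that depends on $\eps$. By translation invariance, the sum of $\hat h_s^z(\La_{3m}(y))$ over all $y$, or over all $z$, is at most $Cm^d\hat H_s$. So the Cauchy--Schwarz inequality gives, for a regular $s$ and a set $X$ of $O(t^d)$ sites,
\begin{equation}\label{eq:err}
 \sup_z\sum_{y\in X}r_s(y,z)+\sup_y\sum_{z\in X}r_s(y,z)=o(t^d).
\end{equation}

\begin{lemma}\label{lem:transfer}
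Let $|v|\leq2$ and $b,\delta>0$. Suppose that, for all large $s$,
\begin{equation}\label{eq:hyp}
 \sum_{z\in\La_{bs}(sv)}G_s(\La_1,z)\geq\delta s^d.
\end{equation}
Then, for each $\eps\in(0,\frac14]$, all large $t$ and all ensembles $\rho$,
\[
 \sum_{z\in\La_{(b+10\eps)t}(tv)}(\Phi^t\rho)[z]\geq c\,\delta t^d\rho[\La_{\eps t}].
\]
\end{lemma}

\begin{proof}
Choose a regular $s\in[t-2\eps t,t-\eps t]$. By \eqref{eq:loc}, $\rho':=\Phi^{t-s-m}\rho$ satisfies $\rho'[\La_{5\eps t}]\geq\rho[\La_{\eps t}]$. For $y\in\La_{5\eps t}$, take an even $y'$ with $|y-y'|\leq1$. Then $\La_1(y')\subset\La_2(y)$ and $\La_{bs}(y'+sv)\subset\La_{(b+10\eps)t}(tv)$. By \eqref{eq:hyp} and \eqref{eq:err}, the sum of $g_s(y,z)$ over $z$ in the latter box is at least $\delta(t/2)^d-o(t^d)$. Apply Lemma~\ref{lem:glue} to $\rho'$ and $X=\La_{5\eps t}$, and sum over $z$.
\end{proof}

Proposition~\ref{prop:vol}, applied to the part of $\omega_{\La_1}$ orthogonal to $1$, gives \eqref{eq:hyp} with $v=0$ and $b=3$. Take $\eps=\frac14$ and use an even translation. We obtain, for all large $r\in\mathbb{N}$, all $w\in\R$ and all ensembles $\rho$,
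\begin{equation}\label{eq:fill}
 \sum_{z\in\La_{7r}(w)}(\Phi^r\rho)[z]\geq c\,r^d\rho[\La_{r/5}(w)].
\end{equation}

\section{Long-time behavior in a fixed direction}\label{sec:dir}

Theorem~\ref{thm:dir} is a finite-size criterion, of the kind familiar from equilibrium statistical mechanics \cite{Sim}: a small signal at one scale implies exponential decay.

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
Suppose that \eqref{eq:dir} fails. By monotonicity, we may assume that $\eta\leq1$ and $a+5d\eta<c_*(\xi)$. For any $\delta>0$, there are arbitrarily large $t$ with
\begin{equation}\label{eq:small}
 G_t\bigl(\La_{\eta t},\{x\mid x\cdot\xi\geq at\}\bigr)\leq\delta.
\end{equation}
Let $\ell:=2\lfloor\eta t/2\rfloor$, and tile the lattice by the cubes $X_u:=u+[0,\ell)^d$, $u\in\ell\Z$. The number of $w\in\ell\Z$ with $|w|\leq4t$ is bounded by some $K=K(\eta)$. Set
\[
 \rho^{(n)}:=\Phi^{n(t+m)}\omega_{\La_1},\qquad f_n(u):=\rho^{(n)}[X_u].
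\]

Fix $u$. Let $Z$ be the union of the cubes $X_w$ with $|u-w|\leq3t$, and let $Z'$ be the union of those among them with $(u-w)\cdot\xi\geq(a+d\eta)t$. By \eqref{eq:small} and subadditivity, $G_t(Z',X_u)\leq K\delta$.

Let $A$ be a random operator with the ensemble $\rho^{(n)}$, and let $\beta$ be the automorphism of the next $m$ steps. Let $B\in\A_Z$ be a Haar unitary on $X_u$, evolved backwards through the $t$ steps that follow $\beta$. These three objects are independent. With $L:=\Pi_{Z'}B$,
\[
 f_{n+1}(u)=\tfrac12\E\|[\beta(A),B]\|_2^2\leq\E\|[\beta(A),E_{Z'}B]\|_2^2+\E\|[\beta(A),L]\|_2^2.
\]
The operator $E_{Z'}B$ lies in $\A_{Z\setminus Z'}$ and has norm at most $1$. By \eqref{eq:loc}, the first term is at most $4\rho^{(n)}[(Z\setminus Z')^{2m}]$.

In the second term we may replace $A$ by $A':=\Pi_{Z^{2m}}A$, since $\beta(A-A')$ commutes with $\A_Z$. We have $\|L\|\leq2$ and $\E\|L\|_2^2\leq K\delta$. By Lemma~\ref{lem:mix}, this term is at most
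\[
 2\E\tau\bigl(\beta(A'^*A')LL^*\bigr)+2\E\tau\bigl(\beta(A'A'^*)L^*L\bigr)\leq4\delta'\rho^{(n)}[Z^{2m}],
\]
where $\delta':=K\delta+4t^{-2}$. As $2m\leq\ell$, we get
\[
 f_{n+1}(u)\leq4\sum_{|u-w|\leq4t}\bigl(\mathbf 1_{\{(u-w)\cdot\xi\leq(a+2d\eta)t\}}+\delta'\bigr)f_n(w).
\]
For $\theta>0$, the sums $F_n:=\sum_ue^{\theta u\cdot\xi/t}f_n(u)$ therefore satisfy
\[
 F_{n+1}\leq4K\bigl(e^{\theta(a+2d\eta)}+\delta'e^{4d\theta}\bigr)F_n.
\]
Choose $\theta$ with $8K\leq e^{\theta d\eta}$. Then choose $\delta$ and $t$ so that the second term in the parentheses does not exceed the first. This gives $F_n\leq e^{\theta(a+3d\eta)n}F_0$. Hence the sum of $\rho^{(n)}[x]$ over $x\cdot\xi\geq(a+4d\eta)nt$ decays exponentially in $n$. The intermediate times are covered by \eqref{eq:loc}, and $m/t$ is as small as we wish. Thus $c_*(\xi)\leq a+5d\eta$, a contradiction.
\end{proof}

\section{Long-time behavior in all directions}

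\subsection{Convergence to $0$}\label{sub:out}

\begin{proposition}\label{prop:out}
The set $\Upsilon\subset[-2,2]^d$ is compact and convex, has non-empty interior, and has the support function $c_*$. For any closed $\K\subset\R\setminus\Upsilon$, the sum $\sum_{x\in t\K}G_t(\La_1,x)$ decays exponentially, and \eqref{eq:out} holds. The set \eqref{eq:Ups} of the reversed circuit is $-\Upsilon$.
\end{proposition}

\begin{proof}
Let $\mathscr S$ be the set of those $v\in\R$ which have no neighborhood $\mathscr O$ such that $\sum_{x\in t\mathscr O}G_t(\La_1,x)$ decays exponentially. The terms vanish for $|x|>2t+1$. So $\mathscr S$ is a compact subset of $[-2,2]^d$ and, by a finite covering, exponential decay holds on every closed set disjoint from $\mathscr S$.

The terms are at most $1$, and by Proposition~\ref{prop:vol} their total sum is at least $ct^d$. Hence $\mathscr S$ has positive volume. It follows from \eqref{eq:speed} that $c_*(\xi)=\max_{v\in\mathscr S}v\cdot\xi$. Therefore $\Upsilon$ is the convex hull of $\mathscr S$.

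For fixed finite $X,Y$, subadditivity and even translations bound $G_t(X,Y+x)$ by finitely many terms $G_t(\La_1,x')$ with $|x'-x|\leq C$. Since $\K$ is at a positive distance from $\Upsilon$, \eqref{eq:CG} yields \eqref{eq:out}. The reversal interchanges the arguments of $G_t$, so the same bound shows that it replaces $\mathscr S$ by $-\mathscr S$.
\end{proof}

\subsection{Convergence to the scrambled value}\label{sub:in}

We begin with a lower bound that is averaged over the target.

\begin{lemma}\label{lem:att}
For every $\eps>0$, there exist $\eta,\delta>0$ such that, for all large $t$, all $v\in\Upsilon$ and all ensembles $\rho$,
\begin{equation}\label{eq:att}
 \sum_{z\in\La_{\eps t}(tv)}(\Phi^t\rho)[z]\geq\delta t^d\rho[\La_{\eta t}].
\end{equation}
\end{lemma}

\begin{proof}
Call $v$ attainable if, for each $\eps$, \eqref{eq:att} holds with constants that may depend on $v$. It suffices to show that all points of $\Upsilon$ are attainable; uniformity then follows by taking a finite $\eps/2$-net.

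The attainable set is clearly closed. Let $v,v'$ be attainable, and let $\eta'$ correspond to $v'$ and $\eps$. Apply \eqref{eq:att} for $v$, with $\eta'/2$ in place of $\eps$, during the time $t_1=\lfloor t/2\rfloor$. This gives $(\Phi^{t_1}\rho)[\La_{\eta't_1/2}(t_1v)]\geq c\rho[\La_{\eta t_1}]$. For the remaining time apply \eqref{eq:att} for $v'$, translated to an even site next to $t_1v$. We see that $(v+v')/2$ is attainable. So the attainable set is convex. By Straszewicz's theorem, a compact convex set is the closed convex hull of its exposed points, and it remains to treat these.

Let $v$ be the only point of $\Upsilon$ with $v\cdot\xi=c_*(\xi)$, and let $\eta>0$ be small. For some $a<c_*(\xi)$, the closed set $\{w\mid w\cdot\xi\geq a,\ |w-v|\geq\eta\}$ is disjoint from $\Upsilon$. By Theorem~\ref{thm:dir} and Proposition~\ref{prop:out}, there is $\delta>0$ such that
\[
 G_t(\La_{\eta t},\La_{\eta t}(tv))\geq\delta\qquad\text{for all large } t.
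\]
For a large $s$, put $r:=\lceil5\eta s\rceil$ and $t:=s-2r$. Apply \eqref{eq:fill} to $\Phi^t\omega_{\La_{\eta t}}$, and then, for the reversed circuit, to $\hat\Phi^{t+r}\omega_z$. By \eqref{eq:dual},
\[
 \sum_{z\in\La_{7r}(tv)}G_{t+r}(\La_{\eta t},z)\geq c\delta r^d,\qquad\sum_{x\in\La_{7r}}G_s(x,z)\geq cr^dG_{t+r}(\La_{\eta t},z).
\]
Thus some $x\in\La_{7r}$ satisfies $\sum_{z\in\La_{7r}(tv)}G_s(x,z)\geq c\delta r^d$. After an even translation, this gives \eqref{eq:hyp} with $b=C\eta$, where $C$ is an absolute constant. Since $\eta$ is arbitrary, Lemma~\ref{lem:transfer} shows that $v$ is attainable.
\end{proof}

To pass to a single target, we use the idea of the Steinhaus theorem: a convolution is bounded below on a whole box.

\begin{lemma}\label{lem:box}
There exist $b,c,C>0$ such that, for every large $r$, one can find a time $n\leq5r$ and a site $w\in\La_{10r}$ with $\hat H_n\leq Cr^{d-1}$ and
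\[
 G_n(\La_1,z)\geq c\qquad\text{for all even } z\in\La_{br}(w).
\]
\end{lemma}

\begin{proof}
We work at the scale $t=5r$, and let $H_s$ refer to $\Phi^s\omega_{\La_1}$. By Lemma~\ref{lem:ent}, there is $s\in[r,2r]$ such that $H_s$, $\hat H_s$ and $\hat H_{2s+m}$ are at most $Cr^{d-1}$. Put $n:=2s+m$ and
\[
 u(y):=G_s(\La_1,y),\qquad\hat u(y):=G_s(y,0),\qquad f(z):=r^{-d}\sum_yu(y)\hat u(y-z).
\]
The functions $u,\hat u$ take values in $[0,1]$ and vanish outside $\La_{5r}$. By Proposition~\ref{prop:vol}, their sums are at least $cr^d$. Hence $f(w)\geq c$ for some $w\in\La_{10r}$. By \eqref{eq:shift} and the Cauchy--Schwarz inequality, $|f(z)-f(w)|\leq C(|z-w|/r)^{1/2}$. So $f\geq c/2$ on $\La_{br}(w)$ for a small $b$.

For an even $z$, Lemma~\ref{lem:glue} gives $G_n(\La_1,z)\geq\frac p4u(y)\bigl(\hat u(y-z)-r_s(y,z)\bigr)$. Averaging over $y\in\La_{5r}$ and using \eqref{eq:err}, we get $G_n(\La_1,z)\geq cf(z)-o(1)$.
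\end{proof}

\begin{proposition}\label{prop:point}
For every compact $\K\subset\inter\Upsilon$, there exist $\eta,\delta>0$ such that $(\Phi^t\rho)[z]\geq\delta$ for all large $t$, all even $z\in t\K$, and all ensembles $\rho$ that occupy $\La_{\eta t}$.
\end{proposition}

\begin{proof}
Let $r:=\lfloor\eps t\rfloor$, take $n,w$ from Lemma~\ref{lem:box}, and put $t':=t-n-m$. If $\eps=\eps(\K)$ is small, then $(z-w)/t'\in\Upsilon$. Let $X:=\La_{br/2}(z-w)$. By Lemma~\ref{lem:att}, for suitable $\eta,\delta_1>0$,
\[
 \sum_{y\in X}(\Phi^{t'}\rho)[y]\geq\delta_1t^d.
\]
For $y\in X$ and an even $y'\in\La_1(y)$, we have $G_n(\La_2(y),z)\geq G_n(\La_1,z-y')\geq c$. The time $n$ is regular. So Lemma~\ref{lem:glue} and \eqref{eq:err} give
\[
 |X|\,(\Phi^t\rho)[z]\geq\frac p4\sum_{y\in X}(\Phi^{t'}\rho)[y]\,g_n(y,z)\geq c\,\delta_1t^d-o(t^d).\qedhere
\]
\end{proof}

We now improve $\delta$ to $1$. An observer who moves along a typical ray loses sight of the operator only polylogarithmically many times, by the entropy bound. By Proposition~\ref{prop:point}, each such loss is unlikely to last long.

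\begin{proposition}\label{prop:cover}
Let an ensemble $\rho$ occupy $\Z$, let $\rho_n:=\Phi^n\rho$, and let $\K\subset\inter\Upsilon$ be compact. Then there exist $C>0$ and $\gamma\in(0,\frac12)$ such that, for large $t$,
\[
 \sum_{t/3\leq n\leq t}\ \sum_{y\in n\K}\bigl(1-\rho_n[\La_{2m}(y)]\bigr)\leq Ct^{d+1-\gamma}.
\]
\end{proposition}

\begin{proof}
Choose compact sets with $\K\subset\inter\K'$, $\K'\subset\inter\K''$ and $\K''\subset\inter\Upsilon$. Take $\eta,\delta$ from Proposition~\ref{prop:point} for $\K''$. For $v\in\K'$, let $x_n$ be an even site nearest to $nv$.

For $n\geq1$, we observe those edges of the first layer after time $n$ which lie in $\La_m(x_n)$. Let $\zeta_n=1$ if one of them clicks, and $\zeta_n=0$ otherwise. Set $\zeta_0:=1$. This is a classical random sequence, and averaging over its values recovers the channel $\Phi$. Put
\[
 a_k(v):=\mathbb{P}(\zeta_k=1,\ \zeta_{k+1}=0).
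\]

\emph{Step 1. Losses are rare.} For $k\geq1$, we have $a_k(v)=\tr(R\rho_k)$ with an operator $0\leq R\leq1$ that acts on $\Hs_Y$, $Y:=\La_{2m}(x_k)$. The identity operator causes no clicks, so $\langle1,R1\rangle=0$. Moreover, $R\leq\hat\Phi(R')$, where $R'$ is the tensor product of $\bar W^*\bar W$ over the edges observed after time $k+1$, extended by the identity. There are at least $m$ such edges, and $\hat\Phi$ preserves the normalized trace. Hence $q^{-2|Y|}\tr R\leq(1-p/2)^m$, and \eqref{eq:effect} gives
\[
 a_k(v)\leq10h_k(\La_{2m}(x_k))+t^{-2}.
\]
A given edge lies in $\La_{2m}(x_k)$ for a set of $v$ of volume at most $C(m/k)^d$. By Lemma~\ref{lem:ent}, $\sum_{k\leq t}k^{-d}H_k\leq C\log t$. Therefore,
\begin{equation}\label{eq:rare}
 \int_{\K'}\sum_{k=0}^ta_k(v)\,dv\leq Cm^{d+1}.
\end{equation}

\emph{Step 2. Losses are short.} Suppose that $\zeta_k=1$. Right after the click, the conditional ensemble occupies $\La_m(x_k)$; for $k=0$ this holds because $t$ is large. Every later Kraus operator acts on one edge $e$ and commutes with $\Pi_e$. Hence, \emph{whatever the later outcomes are}, the conditional ensemble at a time $n\geq k+m$ occupies
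\[
 \La_{m+2(n-k)}(x_k)\subset\La_{6(n-k)}(x_n).
\]
Fix an integer $M$ with $\eta(M-1)\geq6$, and put $n_j:=k+M^jm$. Apply Proposition~\ref{prop:point}, translated to $x_{n_j}$, to the time interval from $n_j$ to $n_{j+1}$. Together with \eqref{eq:click}, it gives
\[
 \mathbb{P}(\zeta_{n_{j+1}}=1\mid\zeta_0,\dots,\zeta_{n_j-1})\geq p\delta\qquad\text{on the event } \zeta_k=1.
\]
Using this for $j=0,2,4,\dots$, we find $\vartheta\in(0,1)$ such that, for all $n>k$,
\[
 \mathbb{P}(\zeta_k=1,\ \zeta_{k+1}=\dots=\zeta_n=0)\leq C\Bigl(\frac m{n-k}\Bigr)^{\vartheta}a_k(v).
\]

\emph{Step 3.} Sum the last inequality over $0\leq k<n\leq t$. By \eqref{eq:rare},
\[
 \int_{\K'}\sum_{n\leq t}\mathbb{P}(\zeta_n=0)\,dv\leq Cm^{d+2}t^{1-\vartheta}.
\]
Let $n\geq t/3$ and $y\in n\K$. The velocities with $|nv-y|<\frac12$ form a cube of volume $n^{-d}$ in $\K'$, and these cubes are disjoint for different $y$. For such $v$ we have $\La_m(x_n)\subset\La_{2m}(y)$, and so $\mathbb{P}(\zeta_n=0)\geq1-\rho_n[\La_{2m}(y)]$. The statement follows with $\gamma=\vartheta/2$.
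\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Proposition~\ref{prop:out}, only the second item remains. We may assume that $t$ is large and $\|A\|_2=\|B\|_2=1$. Replacing $B$ by one of $2^d$ translates and enlarging $\K$ slightly, we may also assume that $x$ is even.

Consider the pairs $(n,y)$ with $t/3\leq n\leq2t/3$ and $|y-nx/t|\leq\eps t$. There are at least $ct^{d+1}$ of them. If $\eps=\eps(\K)$ is small, both $y/n$ and $(x-y)/(t-n)$ stay in a compact subset of $\inter\Upsilon$. Let $a:=\alpha_n(A)$, let $b$ be $B_x$ evolved backwards through the last $t-n$ steps, and let $Y:=\La_{2m}(y)$. The operators $a,b$ are independent, and the expectation in \eqref{eq:otoc} equals $F:=\E\,\tau(a^*b^*ab)$.

Apply Proposition~\ref{prop:cover} to $\kb AA$ and, for the reversed circuit, to $\kb BB$. Apply also Lemma~\ref{lem:ent} to $\kb AA$. By averaging over $(n,y)$, we find a pair with
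\[
 \E\|E_Ya\|_2^2+\E\|E_Yb\|_2^2+h_n(Y)\leq Ct^{-\gamma}.
\]
The expression $\tau(a^*b^*ab)$ is a quadratic form in $a$ of norm at most $\|B\|^2$. By \eqref{eq:inv}, conjugating $a$ by a Haar unitary on $Y$ changes $F$ by $O(t^{-\gamma/2})$. Next, replace $a,b$ by $\Pi_Ya,\Pi_Yb$. Their operator norms stay bounded, so the error is again $O(t^{-\gamma/2})$.

Now $E_Ya=E_Yb=0$, and hence $\sum_{k\geq0}P_k^*b^*P_k=0$. Writing $a=\sum_{i\geq1}P_i\otimes a_i$, we get from \eqref{eq:twirl} that the Haar average equals
\[
 \frac1N\sum_{i,k\geq1}\tau\bigl((P_k\otimes a_i)^*b^*(P_k\otimes a_i)b\bigr)=-\frac1N\sum_{i\geq1}\tau(a_i^*b^*a_ib).
\]
Its modulus is at most $4\|B\|^2/N$, where $N=q^{2|Y|}-1\geq t$. This proves \eqref{eq:otoc}, with $\gamma/2$ in place of $\gamma$.

Finally,
\[
 \mathcal{C}_t(x)=\E\,\tau\bigl(\alpha_t(A^*A)B_xB_x^*\bigr)+\E\,\tau\bigl(\alpha_t(AA^*)B_x^*B_x\bigr)-2\operatorname{Re}F.
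\]
By Lemma~\ref{lem:mix}, each of the first two terms is $1+O(e^{-ct})$, and \eqref{eq:in} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:size}]
Fix $k$, and let $B\neq1$ be a string on $\La_k$. For any string $P$ we have $B_x^*PB_x=\chi(P)P$. As $B$ varies, $\chi$ runs over all non-trivial characters of the group of strings on $\La_k(x)$, taken modulo phases. The expectation in \eqref{eq:otoc} is the mean of $\chi(P)$ for the random string $P$. Hence the restriction of $P$ to $\La_k(x)$ converges in law to the uniform distribution, uniformly in $x\in t\K$, for any compact $\K\subset\inter\Upsilon$.

Under the uniform distribution, the fraction of sites of $\La_k(x)$ in the support differs from $1-q^{-2}$ by $O(k^{-d/2})$ in mean. Tile the lattice by such boxes. By Proposition~\ref{prop:out} and the second inequality in \eqref{eq:CG}, the sites at a distance more than $\eps t$ from $t\Upsilon$ contribute $o(1)$ to the mean of $N_t$. The $\eps t$-neighborhood of the boundary of $t\Upsilon$ contains $O(\eps t^d)$ sites. It remains to let $t\to\infty$, and then $k\to\infty$ and $\eps\to0$.
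\end{proof}

\end{document}
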